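# The Alperin–McKay conjecture for blocks of maximal defect

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $\ell$ and every finite group, we show that there is a McKay bijection respecting Brauer's correspondence of $\ell$-blocks. The Alperin–McKay conjecture therefore holds for all blocks of maximal defect, and in particular for principal blocks.

For $\ell\neq5,7$ the same bijection preserves character degrees up to sign modulo $\ell$, as conjectured by Isaacs and Navarro. For $\ell=5,7$ we obtain this congruence for all groups without a composition factor in an explicit finite list.

Both properties are expressed by one congruence between character values on the centralizer of a Sylow subgroup. In groups of Lie type it comes from comparing Lusztig restriction with ordinary restriction.

## 1 Introduction

For a finite group $X$, let $\mathrm{Irr}_{\ell'}(X)$ be the set of its irreducible complex characters of degree prime to $\ell$. Put

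$$\mathcal E_5=\{J_2,\ HS,\ He,\ Ru,\ Suz,\ Co_1,\ Fi_{22},\ Fi_{23},\ Fi_{24}',\ HN,\ B,\ G_2(4),\ F_4(2),\ {}^2E_6(2)\},$$
$$\mathcal E_7=\{He,\ O'N,\ Co_1,\ Fi_{24}',\ B,\ F_4(2),\ {}^2E_6(2)\},$$

and $\mathcal E_\ell=\emptyset$ for every other prime $\ell$. We prove the following.

**Theorem A.** *Let $P$ be a Sylow $\ell$-subgroup of a finite group $X$.*

*(a) There is a bijection $\mathrm{Irr}_{\ell'}(X)\to\mathrm{Irr}_{\ell'}(\mathrm N_X(P))$, $\chi\mapsto\chi^*$, such that the $\ell$-blocks of $\chi$ and $\chi^*$ are always Brauer correspondents.*

*(b) If no composition factor of $X$ lies in $\mathcal E_\ell$, in particular if $\ell\ne5,7$, it can be chosen so that also $\chi(1)\equiv\pm\chi^*(1)\pmod\ell$ for all $\chi$.*

### 1.A Two refinements of McKay's equality

The existence of some bijection between these two sets is McKay's conjecture, whose proof was completed by Cabanes and Späth [CS26].

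Alperin [Al76] predicted that each block has as many characters of height zero as its Brauer correspondent. Part (a) is this statement for the blocks with defect group $P$. For instance, the number of characters of $\ell'$-degree in the principal block of $X$ is the class number of $\mathrm N_X(P)/[P,P]\,\mathrm O_{\ell'}(\mathrm N_X(P))$.

The congruence in (b) is Conjecture A of Isaacs and Navarro [IN02]. Together with (a), it is their Conjecture B for blocks of maximal defect.

### 1.B Earlier results

Both refinements are known for blocks with cyclic defect groups [IN02] and for $\ell$-solvable groups [Tu08]. They are also known for symmetric and alternating groups, and for their double covers when $\ell$ is odd [Fo03], [Na09], [Gr11]. Späth [S13] reduced them to inductive conditions on simple groups.

For $\ell=2$, part (a) is due to Brough and Ruhstorfer [BR22], and Ruhstorfer [Ru25] has treated all $2$-blocks. For odd primes the closest work concerns particular families of groups. Malle obtained degree congruences for groups of Lie type in [Ma07], and studied the inductive conditions for abelian Sylow subgroups in [Ma14]. In type A, Cabanes and Späth verified the inductive conditions for the congruence [CS17a, Thm 7.6] and for blocks of maximal defect [CS15]; see also [Ru22].

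The recent preprint [OAI26] on Alperin's weight conjecture yields the Alperin–McKay equality for abelian defect groups. The Galois refinement proposed in [IN02], proved in [RS25], goes in another direction and is not used here.

### 1.C The inductive form

Fix a maximal ideal $\mathfrak l\ni\ell$ of the ring of algebraic integers. We write $\equiv$ for congruence modulo $\mathfrak l$ in the localization at $\mathfrak l$. The two properties in Theorem A together say that $\chi\equiv\pm\chi^*$ on $\mathrm C_X(P)$. We prove this in a form that includes automorphisms and strengthens [CS26, Thm B]. The relation $\geq_c$ is recalled in Definition 2.2.

**Theorem B.** *Let $X\trianglelefteq A$ be finite groups and $P$ a Sylow $\ell$-subgroup of $X$. There is an $\mathrm N_A(P)$-equivariant bijection $\mathrm{Irr}_{\ell'}(X)\to\mathrm{Irr}_{\ell'}(\mathrm N_X(P))$, $\chi\mapsto\chi^*$, such that*
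$$(A_\chi,X,\chi)\geq_c(\mathrm N_A(P)_\chi,\mathrm N_X(P),\chi^*)$$
*by means of projective representations $\mathcal P,\mathcal P'$ with*
$$\frac{\operatorname{tr}\mathcal P(x)}{\chi(1)}\equiv\frac{\operatorname{tr}\mathcal P'(x)}{\chi^*(1)}\qquad\text{for all }x\in\mathrm C_A(P)_\chi .$$
*If no composition factor of $X$ lies in $\mathcal E_\ell$, one can also arrange that $\chi(1)\equiv\pm\chi^*(1)$.*

### 1.D Groups of Lie type

Most of the work concerns groups $G=\mathbf G^F$ in characteristic different from $\ell$. The McKay bijection for $G$ is derived from Malle's bijection $\tilde\Omega$ for an overgroup $\tilde G$ with connected centre. Let $\tilde L$ be the centralizer of the relevant Sylow torus. We show that on $\tilde L$
$$\tilde\chi\ \equiv\ {}^*\!R^{\tilde G}_{\tilde L}\tilde\chi\ =\ \pm\,\tilde\Omega(\tilde\chi).$$
Since $\tilde L$ contains the centralizer of a Sylow $\ell$-subgroup, this controls blocks and degrees together, at bad primes too.

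The descent from $\tilde G$ to $G$ needs care in type D. There, the characters with good extension properties supplied by [CS26] are not known to lie in corresponding blocks.

### 1.E The present paper

Chapter 2 sets up the relation of Theorem B, and Chapter 3 reduces that theorem to quasisimple groups. Chapter 4 treats groups of Lie type in non-defining characteristic, and Chapter 5 the other groups.

We rely on the classification of finite simple groups, and on [CS26] and the papers leading to it. For sporadic groups we use Breuer's computations [Bre]. The preprint [OAI26] is used only for the $5$-blocks of the covers of ${}^2E_6(2)$.

We do not treat blocks of smaller defect. Removing the sets $\mathcal E_5$ and $\mathcal E_7$ is a finite check on character tables (Remark 5.5), which we have not carried out.

## 2 Background results

Let $k$ be the residue field at $\mathfrak l$. Every generalized character $\chi$ satisfies
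$$\chi(x)\equiv\chi(x_{\ell'}).\tag{2.1}$$

A *setting* $(A,G,H)$ consists of finite groups $G\trianglelefteq A$ and a subgroup $H\le A$ containing $\mathrm N_A(P)$, for a fixed Sylow $\ell$-subgroup $P$ of $G$. We then write $N=G\cap H$. Note that $A=GH$ and $\mathrm C_A(G)\le H$.

### 2.A Blocks of maximal defect

Let $\mathcal Z$ be the algebra of $\mathrm N_G(P)$-fixed points in $k\,\mathrm C_A(P)$. It is graded by $A/G$, with components $\mathcal Z_a$. It does not change when $(A,G)$ is replaced by $(H,N)$. For a character $\rho$ of $\ell'$-degree, put $\omega_\rho(z)=\rho(z)/\rho(1)\in k$.

**Lemma 2.1.**

*(a) If a character $\rho$ of $A$ restricts to an element of $\mathrm{Irr}_{\ell'}(G)$, then $\omega_\rho\colon\mathcal Z\to k$ is an algebra homomorphism.*

*(b) For $\chi\in\mathrm{Irr}_{\ell'}(G)$ and $\psi\in\mathrm{Irr}_{\ell'}(N)$, the following are equivalent: $\mathrm{bl}(\psi)^G=\mathrm{bl}(\chi)$; $\omega_\chi=\omega_\psi$ on $\mathcal Z_1$; $\chi/\chi(1)\equiv\psi/\psi(1)$ on $\mathrm C_G(P)$.*

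*Proof.* By Schur's lemma, $\omega_\rho$ is multiplicative on $(kA)^G$. For $x\in\mathrm C_A(P)$, Sylow's theorem in $\mathrm C_G(x)$ gives $x^G\cap\mathrm C_A(P)=x^{\mathrm N_G(P)}$. So the Brauer homomorphism $\mathrm{Br}\colon(kA)^G\to\mathcal Z$ is surjective. Since $z-\mathrm{Br}(z)$ is a combination of sums over nontrivial $P$-orbits, $\omega_\rho(z)=\omega_\rho(\mathrm{Br}(z))$. This proves (a).

It also shows that $\omega_\chi\circ\mathrm{Br}$ is the central character of $\mathrm{bl}(\chi)$, and similarly for $\psi$. The first equivalence in (b) now follows from Brauer's first main theorem for $G$ and $N$. The second holds because the orbits of $\mathrm N_G(P)$ on $\mathrm C_A(P)$ have length prime to $\ell$. ∎

In the situation of (b) we say that $\chi$ and $\psi$ lie in *corresponding blocks*.

### 2.B Linked characters

For projective representations associated with an invariant character, see [N18, Ch. 5].

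**Definition 2.2.** In a setting $(A,G,H)$, characters $\chi\in\mathrm{Irr}_{\ell'}(G)$ and $\psi\in\mathrm{Irr}_{\ell'}(N)$ are *linked* if $H_\chi=H_\psi$ and there are projective representations $\mathcal P$ of $A_\chi$ and $\mathcal P'$ of $H_\psi$, associated with $\chi$ and $\psi$, such that:

(i) their factor sets consist of roots of unity and agree on $H_\psi\times H_\psi$;

(ii) each $x\in\mathrm C_A(G)$ acts by the same scalar in $\mathcal P$ and $\mathcal P'$;

(iii) $\operatorname{tr}\mathcal P(x)/\chi(1)\equiv\operatorname{tr}\mathcal P'(x)/\psi(1)$ for all $x\in\mathrm C_A(P)_\chi$.

The *ratio* of the pair is $\chi(1)/\psi(1)\in\mathbb F_\ell^\times$. A *linking* is an $H$-equivariant bijection $\mathrm{Irr}_{\ell'}(G)\to\mathrm{Irr}_{\ell'}(N)$ under which each character is linked to its image. It is *signed* if all ratios are $\pm1$.

Conditions (i) and (ii) define $(A_\chi,G,\chi)\geq_c(H_\psi,N,\psi)$. By (i), $\mathcal P$ and $\mathcal P'$ become ordinary representations in a finite central extension of $A_\chi$ containing $G$ as a normal subgroup. So the traces are algebraic integers, and by (2.1) it suffices to check (iii) on $\ell'$-elements.

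We may multiply $\mathcal P$ and $\mathcal P'$ by the same function from $A_\chi/G$ to the roots of unity, so either of them can be prescribed. Hence linkings can be composed, and the ratios multiply.

The block isomorphism relation $\geq_b$ of [NS14] and [S18] requires (i) and (ii). It also requires that, for all $G\le J\le A_\chi$, the resulting bijection $\mathrm{Irr}(J\mid\chi)\to\mathrm{Irr}(J\cap H\mid\psi)$ be compatible with block induction. The idea of expressing this through traces is from [NS14].

**Lemma 2.3.** *If $H_\chi=H_\psi$ and $(A_\chi,G,\chi)\geq_b(H_\psi,N,\psi)$, then $\chi$ and $\psi$ are linked.*

*Proof.* Let $x\in\mathrm C_A(P)_\chi$ be an $\ell'$-element. After a common rescaling, $\mathcal P$ and $\mathcal P'$ afford characters of $G\langle x\rangle$ and $N\langle x\rangle$, and these lie in corresponding blocks. Apply Lemma 2.1(b) to $G\langle x\rangle$. ∎

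**Remark 2.4.** Being linked depends only on the image $\Gamma$ of $H_\chi$ in $\mathrm{Aut}(G)$. For $\geq_c$ this is the Butterfly Theorem [S18, Thm 2.16].

To see it, let $\mathcal D,\mathcal D'$ afford $\chi,\psi$. Let $\Gamma[\chi]$ be the group of pairs $(a,T)$ with $a\in\Gamma$ and $T\mathcal D(g)T^{-1}=\mathcal D(a(g))$ for all $g\in G$. Define $\Gamma[\psi]$ similarly. Both are central extensions of $\Gamma$ by $\mathbb C^\times$.

Write $c_h$ for conjugation by $h$. Conditions (i) and (ii) say that
$$\iota\colon(c_h,\lambda\mathcal P(h))\longmapsto(c_h,\lambda\mathcal P'(h))\qquad(h\in H_\chi,\ \lambda\in\mathbb C^\times)$$
is a well-defined isomorphism of central extensions. It sends $(c_n,\mathcal D(n))$ to $(c_n,\mathcal D'(n))$ for $n\in N$. Conversely, such an isomorphism determines $\mathcal P'$ from $\mathcal P$. Condition (iii) says that $\iota$ preserves normalized traces modulo $\mathfrak l$ on those elements $(a,T)$ of finite order for which $a$ centralizes $P$. Elements of $\ell'$-order again suffice.

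### 2.C A criterion

The group $U$ in the next proof is Dade's ramification group [Da73]; compare [KS15]. For characters of $\ell'$-degree the required facts have a short direct proof.

**Proposition 2.5.** *Assume that $H_\chi=H_\psi$ and that $\mathcal P,\mathcal P'$ satisfy (i) and (ii). Let $G\le J\trianglelefteq A_\chi$ be such that (iii) holds on $\mathrm C_J(P)$. If $A_\chi/J\mathrm C_A(G)$ embeds in the direct product of $\mathfrak S_3$ and an abelian group, then $\chi$ and $\psi$ are linked.*

For $J=G$, the assumption on (iii) says that $\chi$ and $\psi$ lie in corresponding blocks.

*Proof.* We may assume that $A=A_\chi$. Passing to a central extension, we may assume that $\mathcal P$ and $\mathcal P'$ are ordinary representations. By Lemma 2.1 they give homomorphisms $\omega,\omega'\colon\mathcal Z\to k$, which agree on $\mathcal Z_1$.

Let $n=|A/G|$. For homogeneous $z$ we have $z^n\in\mathcal Z_1$, so $\omega(z)\ne0$ if and only if $\omega'(z)\neq0$. The set $U=\{a\in A/G\mid\omega(\mathcal Z_a)\ne0\}$ is a subgroup.

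Let $z,z'\in\mathcal Z_a$ with $\omega(z)\ne0$. Then $z'z^{n-1}\in\mathcal Z_1$, whence $\omega(z')/\omega(z)=\omega'(z')/\omega'(z)$. So there is a homomorphism $\mu\colon U\to k^\times$ with
$$\omega=\mu(a)\,\omega'\quad\text{on }\mathcal Z_a\text{ for }a\in U,$$
while both maps vanish on the other components. Since $\mathrm N_A(P)$ preserves $\omega$ and $\omega'$, the subgroup $U$ is normal and $\mu$ is $A$-invariant.

By (ii), $U$ contains the image of $\mathrm C_A(G)$, and $\mu$ is trivial there. By assumption $\mu$ is trivial on $U\cap J/G$. So $\mu$ defines an invariant linear character of a normal subgroup $\bar U$ of $\bar A=A/J\mathrm C_A(G)$.

The group $\bar A'$ has order $1$ or $3$, and $[\bar A',\bar A]=\bar A'$. Hence either $\bar U\cap\bar A'=1$ or $\bar A'\le[\bar U,\bar A]\le\ker\mu$. In both cases $\mu$ extends to $\bar A$. Lift an extension to a complex character and multiply $\mathcal P'$ by it. This preserves (i) and (ii), and gives $\omega=\omega'$, which is (iii). ∎

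## 3 Reduction to quasisimple groups

We follow the reductions of [IMN07], [NS14] and especially [Ro23], keeping track of condition (iii). For related reductions see [S13] and [CS15].

### 3.A Clifford theory

**Lemma 3.1.** *Let $(A,G,H)$ be a setting, let $K\le G$ be normal in $A$, and let $\theta\mapsto\theta'$ be an $H$-equivariant bijection $\mathrm{Irr}_{\ell'}(K)\to\mathrm{Irr}_{\ell'}(K\cap H)$. Assume that for each $P$-invariant $\theta$ there is an $H_\theta$-equivariant bijection*
$$\mathrm{Irr}_{\ell'}(G_\theta\mid\theta)\to\mathrm{Irr}_{\ell'}(N_\theta\mid\theta')$$
*whose pairs are linked in $(A_\theta,G_\theta,H_\theta)$. Then $(A,G,H)$ has a linking with ratios among those of these pairs.*

*Proof.* A character in $\mathrm{Irr}_{\ell'}(G)$ lies over a $P$-invariant $\theta$, unique up to $\mathrm N_G(P)$-conjugacy [N18, Lem. 9.3]. The same holds for $N$ and $K\cap H$. Take the given bijections for representatives of the $\mathrm N_A(P)$-orbits of such $\theta$. The Clifford correspondence and conjugation then yield an $H$-equivariant bijection.

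Let $\chi_0,\psi_0$ be a linked pair with ratio $c$, and put $\chi=\chi_0^G$, $\psi=\psi_0^N$. Let $A_0$ be the stabilizer of $\chi_0$ in $A_\theta$, and $H_0=H\cap A_0$. Then $A_\chi=GA_0$ and $H_\psi=NH_0$. The common factor set is defined on $A_0/G_\theta\cong A_\chi/G$. In the corresponding central extension, $\chi_0$ and $\psi_0$ have extensions $\rho_0$ and $\rho_0'$ to $A_0$ and $H_0$ that realize the link. The induced characters $\rho$ of $A_\chi$ and $\rho'$ of $H_\psi$ extend $\chi$ and $\psi$, and satisfy (i) and (ii).

Let $x\in\mathrm C_A(P)_\chi$. Then $\rho(x)$ is the sum of the traces of $x$ on the $K$-isotypic components that it stabilizes. The group $P$ permutes these components and preserves the traces. Modulo $\mathfrak l$ only the $P$-stable ones count, and these belong to the $\mathrm N_G(P)$-conjugates of $\theta$. The same applies to $\rho'$. Therefore
$$\rho(x)\equiv\sum_n\rho_0(nxn^{-1})\equiv c\sum_n\rho_0'(nxn^{-1})\equiv c\,\rho'(x),$$
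where $n$ runs over those representatives of $\mathrm N_G(P)_\theta\backslash\mathrm N_G(P)$ with $nxn^{-1}\in A_\theta$. Taking $x=1$ shows that the ratio is $c$, and (iii) follows. ∎

**Lemma 3.2.** *Let $K\le G$ be normal subgroups of $A$, and $\mathrm N_A(P\cap K)\le H\le A$. If $(A,K,H)$ has a (signed) linking, then so does $(A,G,H)$.*

*Proof.* By Lemma 3.1 it suffices to consider characters above an $A$-invariant $\theta\in\mathrm{Irr}_{\ell'}(K)$. Let $\mathcal R,\mathcal R'$ link $\theta$ with its image $\theta'$.

By [Ro23, Prop. 2.2] and its proof, there is an $H$-equivariant bijection $\mathrm{Irr}(G\mid\theta)\to\mathrm{Irr}(N\mid\theta')$ with the following property. Each pair $(\chi,\psi)$ satisfies (i) and (ii) through $\mathcal R\otimes\mathcal Q$ and $\mathcal R'\otimes\mathcal Q$, for a projective representation $\mathcal Q$ of $A_\chi/K$. Thus $\chi(1)/\psi(1)=\theta(1)/\theta'(1)$. Condition (iii) is inherited, because $\mathrm C_A(P)\le\mathrm C_A(P\cap K)$. ∎

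### 3.B Products of quasisimple groups

**Definition 3.3.** Let $G$ be quasisimple with $\ell$ dividing $|G/\mathrm Z(G)|$, and let $\Gamma=\mathrm{Aut}(G)_P$. We call $G$ *good* if there is a $\Gamma$-stable subgroup $\mathrm N_G(P)\le M<G$ such that $(G\rtimes\Gamma,G,M\rtimes\Gamma)$ has a linking. We call $G$ *very good* if this can be done with a signed linking, and with $M$ having no composition factor in $\mathcal E_\ell$.

For $\ell\le3$ the two notions coincide. By Remark 2.4, any overgroup inducing $\mathrm{Aut}(G)$ may replace $G\rtimes\Gamma$.

**Lemma 3.4.** *Let $K\trianglelefteq A$ be perfect with $K/\mathrm Z(K)\cong S^n$, where $S$ is simple and its universal covering group $G$ is good with respect to $M$. Then there is a setting $(A,K,H)$ with a linking, in which $H\cap K$ is the image of $M^n$. The linking is signed if the one for $G$ is.*

*Proof.* Write $K=G^n/Z$ with $Z$ central. Let $Q$ and $M_1$ be the images of $P^n$ and $M^n$, and put $H=M_1\mathrm N_A(Q)$. Automorphisms of $K$ lift uniquely to $G^n$, and $H$ acts through $\mathrm{Aut}(G)_M\wr\mathfrak S_n$.

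The product of $n$ copies of the given linking is equivariant for this wreath product and preserves central characters. So it gives an $H$-equivariant bijection $\mathrm{Irr}_{\ell'}(K)\to\mathrm{Irr}_{\ell'}(M_1)$.

We apply Remark 2.4 to $\chi=\chi_1\times\dots\times\chi_n$. Conjugating in the wreath product, we may assume that any two $\chi_i$ are equal or not conjugate under $\mathrm{Aut}(G)$. The central extension attached to $\chi$ is then generated by the tensor products of elements of the extensions attached to the $\chi_i$, and by the permutations of equal tensor factors. Define $\iota$ factor by factor, and send each permutation operator to the corresponding permutation operator. This gives (i) and (ii).

Let $a$ be an $\ell'$-automorphism of $K$ centralizing $Q$. Since $G^n$ is perfect, transfer gives $Z\cap P^n\le[P^n,P^n]$. So $a$ centralizes $P^n$. As $P\not\le\mathrm Z(G)$, it stabilizes each factor. The traces in question are therefore products of traces for the factors, and (iii) follows. ∎

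### 3.C The reduction theorem

**Theorem 3.5.** *Assume that the universal covering group of every nonabelian simple group $S$ of order divisible by $\ell$ is good, and that it is very good when $S\notin\mathcal E_\ell$. Then every setting $(A,G,\mathrm N_A(P))$ has a linking. It has a signed one if no composition factor of $G$ lies in $\mathcal E_\ell$.*

*Proof.* We use induction on $|G:\mathrm Z(G)|$, the abelian case being trivial. None of the groups to which we apply induction acquires a new composition factor in $\mathcal E_\ell$, so the two assertions are proved together. Let $K/\mathrm Z(G)\le G/\mathrm Z(G)$ be a minimal normal subgroup of $A/\mathrm Z(G)$.

*Step 1: there is a linking for $H=K\mathrm N_A(P)$.* By Lemma 3.1 with $\theta'=\theta$, it suffices to consider characters above an $A$-invariant $\theta\in\mathrm{Irr}_{\ell'}(K)$.

There is a central extension $\hat A$ of $A$ by a finite cyclic group $Z$, containing $K$ as a normal subgroup, on which $\theta$ extends to a representation $\mathcal R$. We may assume that $Z$ acts by a faithful character $\lambda$ [N18, Ch. 5]. Denote preimages by hats. The group $\hat H/K$ is the normalizer in $\hat A/K$ of a Sylow $\ell$-subgroup $\bar P$ of $\hat G/K$. Since $|G:K|<|G:\mathrm Z(G)|$, induction gives a linking for $(\hat A/K,\hat G/K,\hat H/K)$.

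By Gallagher's theorem, tensoring with $\mathcal R$ identifies $\mathrm{Irr}_{\ell'}(\hat G/K\mid\lambda^{-1})$ equivariantly with $\mathrm{Irr}_{\ell'}(G\mid\theta)$. The same holds for $N$. If $\bar{\mathcal P},\bar{\mathcal P}'$ realize a link, then $\mathcal R\otimes\bar{\mathcal P}$ and $\mathcal R\otimes\bar{\mathcal P}'$ descend to $A_\chi$ and $H_\chi$, and satisfy (i).

A lift $\hat x$ of $x\in\mathrm C_A(G)$ acts as a scalar in $\mathcal R$. So $[\hat x,\hat G]\le\ker\lambda=1$, and (ii) follows. An $\ell'$-lift of an $\ell'$-element of $\mathrm C_A(P)$ centralizes $\bar P$, by coprime action. This gives (iii). The ratios are unchanged.

*Step 2.* If $K\mathrm N_G(P)<G$, we finish by induction and composition. So assume $G=K\mathrm N_G(P)$. There are three cases.

If $K/\mathrm Z(G)$ is an $\ell$-group, then $K\le\mathrm N_G(P)$. So $P\trianglelefteq G$, and there is nothing to prove.

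If $K/\mathrm Z(G)$ is an $\ell'$-group, then $Y=\mathrm O_{\ell'}(K)P$ is normal in $A$. By [NS14, Thm 5.13, Cor. 5.14], there is an $\mathrm N_A(P)$-equivariant bijection $\mathrm{Irr}_{\ell'}(Y)\to\mathrm{Irr}_{\ell'}(\mathrm N_Y(P))$ whose pairs satisfy $\geq_b$. By Lemma 2.3 it is a linking. Since it respects blocks, it sends extensions of $\theta\in\mathrm{Irr}(\mathrm O_{\ell'}(K))$ to extensions of the Glauberman correspondent of $\theta$. So it is signed, by [Is76, Thm 13.14]. Now apply Lemma 3.2.

Otherwise Lemma 3.4 applies to $[K,K]$. With Lemma 3.2 it gives a linking for a setting $(A,G,H)$ in which $\mathrm Z(G)\le G\cap H<G$. We finish by induction. ∎

## 4 Groups of Lie type in non-defining characteristic

In this chapter $\ell$ is odd, $\mathbf G$ is a simple simply connected algebraic group in characteristic different from $\ell$, and $F$ is a Steinberg endomorphism. We assume that $G=\mathbf G^F$ is quasisimple with noncyclic Sylow $\ell$-subgroups. This rules out ${}^2B_2$ and ${}^2G_2$. For $\ell=3$ we also exclude $\mathrm{SL}_3$, $\mathrm{SU}_3$, $G_2$ and ${}^2F_4$.

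**Theorem 4.1.** *Under these assumptions $G$ is very good, with $M$ the normalizer of a Sylow $d$-torus, for $d$ as below.*

### 4.A Malle's bijection

Let $\mathbf G\le\tilde{\mathbf G}$ be a regular embedding. We take $\tilde{\mathbf G}=\mathrm{GL}_n$ in type A, and $\tilde{\mathbf G}=\mathbf G$ in the other types when $\mathrm Z(\mathbf G)=1$. Groups of $F$-fixed points are denoted by the corresponding italic letters.

Let $E$ be the group of field and graph automorphisms of $G$. When $\mathbf G$ has an exceptional graph endomorphism, $E$ is the cyclic group that it generates. In all cases $E$ embeds in the product of $\mathfrak S_3$ and a cyclic group. The group $A=\tilde G\rtimes E$ induces $\mathrm{Aut}(G)$, and $\mathrm C_A(G)=\mathrm Z(\tilde G)$.

Let $F$ define an $\mathbb F_q$-structure, let $d$ be the order of $q$ modulo $\ell$, and let $\mathbf S$ be a Sylow $d$-torus of $\mathbf G$. For ${}^2F_4$, take instead the Sylow torus attached to $\ell$ in [Ma07, §8]. Put
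$$\mathbf L=\mathrm C_{\mathbf G}(\mathbf S),\quad\tilde{\mathbf L}=\mathrm C_{\tilde{\mathbf G}}(\mathbf S),\quad N=\mathrm N_G(\mathbf S),\quad\tilde N=\mathrm N_{\tilde G}(\mathbf S),\quad\hat N=\mathrm N_{GE}(\mathbf S),\quad H=\tilde N\hat N.$$
Then $\tilde N=N\tilde L$. With $\Delta=\tilde G/G\,\mathrm Z(\tilde G)$, the group $O=\Delta\rtimes E\cong H/N\,\mathrm Z(\tilde G)$ acts on $\mathrm{Irr}(G)$ and $\mathrm{Irr}(N)$.

The group $\mathbf L$ is a torus when $d\le2$, and in untwisted type $D_4$. As the Sylow subgroups are noncyclic, it is also a torus in the exceptional types and in type ${}^3D_4$. The one exception is $E_7$ with $d=4$, where it has type $A_1^3$. See [GM20, §3.5].

Call $\chi\in\mathrm{Irr}(G)$ *split* if $O_\chi=\Delta_\chi E_\chi$ and $\chi$ extends to $GE_\chi$. Call $\psi\in\mathrm{Irr}(N)$ *split* if $O_\psi=\Delta_\psi E_\psi$ and $\psi$ extends to $\hat N_\psi$.

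Let $\tilde{\mathbf L}^*\le\tilde{\mathbf G}^*$ be the dual groups. For semisimple $s\in\tilde L^*$, let $\mathbf L_s\le\mathbf C_s$ be its centralizers in them. For unipotent characters $\lambda$ of $L_s$ and $\nu$ of $C_s$, write $\theta_{s,\lambda}\in\mathrm{Irr}(\tilde L)$ and $\chi_{s,\nu}\in\mathrm{Irr}(\tilde G)$ for their Jordan correspondents.

The following collects what we use from the proof of McKay's conjecture.

**Theorem 4.2 (Malle, Späth, Cabanes–Späth).**

*(a) $\mathrm N_A(P)\le H$ for some Sylow $\ell$-subgroup $P$ of $G$.*

*(b) The characters in $\mathrm{Irr}_{\ell'}(G)$ and $\mathrm{Irr}_{\ell'}(N)$ extend to their stabilizers in $\tilde G$ and $\tilde N$ respectively. Each $\Delta$-orbit in these sets contains a split character.*

*(c) There is a $\mathrm{Lin}(\tilde G/G)\rtimes\hat N$-equivariant bijection*
$$\tilde\Omega\colon\mathrm{Irr}(\tilde G\mid\mathrm{Irr}_{\ell'}(G))\to\mathrm{Irr}(\tilde N\mid\mathrm{Irr}_{\ell'}(N))$$
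*which preserves the underlying character of $\mathrm Z(\tilde G)$.*

*(d) Each $\tilde\chi$ in its domain has the form $\chi_{s,\nu}$, where for some $\lambda$ the multiplicity of $\theta_{s,\lambda}$ in $\tilde\Omega(\tilde\chi)|_{\tilde L}$ is $|\langle R_{L_s}^{C_s}\lambda,\nu\rangle|\ne0$.*

Part (a) is [Ma07, Thm 5.14, §8], with [CS13] for automorphisms. Parts (b) and (c) come from Lusztig's multiplicity freeness theorem and the conditions $\mathbf A(\infty)$, $\mathbf A(d)$ and $\mathbf B(d)$. These are established in [CS13], [MS16], [CS17a], [CS17b], [CS19], [S23] and [CS26, Thms 2.18, 4.1, 6.9].

Part (d) is read from the construction of $\tilde\Omega$ in [CS17a, §6], recalled in [CS26, Prop. 4.14]. There $\nu$ is the member of the $d$-Harish-Chandra series of $(\mathbf L_s,\lambda)$ labelled by a character $\eta$ of the relative Weyl group. The image of $\chi_{s,\nu}$ is induced from the product of $\eta$ and an extension of $\theta_{s,\lambda}$ to its stabilizer. Both numbers in (d) equal $\eta(1)$, by Clifford theory and [BMM93, Thm 3.2].

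For $G_2$, $F_4$ and ${}^2F_4$, the equivariance of this construction is in [CS13]. For $\mathrm{Sp}_4(2^f)$ it can be seen directly. There $|L|$ is odd and $N/L$ is dihedral of order $8$, so one can use canonical extensions. Nontrivial characters of $L$ have stabilizers of order at most $2$ in $N/L$, and the corresponding characters of $G$ are distinguished by their degrees. Over the trivial character, the exceptional graph automorphism interchanges two characters with $\eta(1)=1$ on each side, and fixes the other three.

### 4.B Lusztig restriction modulo $\ell$

Let $Q$ be the Sylow $\ell$-subgroup of $\mathbf S^F$. It is normal in $N$, so $Q\le P$.

**Lemma 4.3.** *We have $\mathrm C_{\tilde G}(P)\le\tilde L$ and $\mathrm C^\circ_{\mathbf G}(Q)=\mathbf L$. No composition factor of $N$ lies in $\mathcal E_\ell$.*

*Proof.* Suppose first that $G$ is not of type ${}^2F_4$. On the cocharacter group $Y$ of $\mathbf S$ we have $F=q\phi$ with $\Phi_d(\phi)=0$. Since $d$ divides $\ell-1$, the lattice $Y\otimes\mathbb Z_\ell$ is the direct sum of the eigenlattices of $\phi$. Let $Y_0$ be the one whose eigenvalue is congruent to $q^{-1}$. Then $Y_0/\ell Y_0$ is a quotient of $Q$.

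An element of $\tilde N$ centralizing $Q$ acts on $Y_0$ with finite order, and trivially modulo $\ell$. As $\ell$ is odd, it acts trivially on $Y_0$. Now $Y_0\otimes\mathbb Q$ is a scalar extension of the $\mathbb Q[\phi]$-vector space $Y\otimes\mathbb Q$, so the element centralizes $\mathbf S$. Thus $\mathrm C_{\tilde N}(Q)=\tilde L$, and the first claim follows from Theorem 4.2(a).

It also follows that the Sylow $d$-torus $\mathbf S$ of the reductive group $\mathbf M=\mathrm C_{\mathbf G}^\circ(Q)$ has trivial relative Weyl group in $\mathbf M$. The order of that group is the product of those degrees of the Weyl group of $\mathbf M$ which contribute a factor $\Phi_d$ to the polynomial order [LT09, Thm 12.20]. The degrees belonging to $[\mathbf M,\mathbf M]$ are at least $2$. So $\mathbf S$ is central in $\mathbf M$, that is, $\mathbf M=\mathbf L$.

For ${}^2F_4(q^2)$ we have $\ell\ge5$ and $Q=P$, and $\mathrm C_{\mathbf G}(P)$ is an $F$-stable Levi subgroup. If it were not a torus, its centre would be a two-dimensional torus with $q^2\pm1$ or $q^2\pm\sqrt2q+1$ rational points. These numbers have $\ell$-part at most $|P|^{1/2}$, a contradiction.

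Finally, $\ell$ divides $q^m\mp1$ only if $\Phi_d$ divides $x^m\mp1$. So $[\mathbf L,\mathbf L]^F$ is an $\ell'$-group. The group $N/L$ is a complex reflection group, and by the Shephard–Todd list it has no composition factor in $\mathcal E_\ell$. ∎

**Lemma 4.4.** *Let $\mathbf K$ be an $F$-stable Levi subgroup of a connected reductive group $\mathbf M$. Assume $\mathbf K=\mathrm C^\circ_{\mathbf M}(R)$ for an $\ell$-subgroup $R\le\mathrm Z(\mathbf K)^F$. Then ${}^*\!R_K^M\rho\equiv\rho|_K$ for every generalized character $\rho$ of $M$.*

*Proof.* We use induction on $\dim\mathbf M$. If $\mathbf K\ne\mathbf M$, choose a noncentral $y\in R$ and put $\mathbf M_1=\mathrm C^\circ_{\mathbf M}(y)$.

Let $x\in K$ be an $\ell'$-element. Then $y$ is a power of the semisimple part of $yx$. So this semisimple part has the same connected centralizer in $\mathbf M$ and in $\mathbf M_1$. The character formula [DM20, Prop. 10.1.2] therefore gives
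$$({}^*\!R_K^M\rho)(yx)=\big({}^*\!R_K^{M_1}(\rho|_{M_1})\big)(yx).$$
By (2.1), these two generalized characters are congruent at $x$, and hence on all of $K$. Apply induction to $\mathbf M_1$. ∎

**Proposition 4.5.** *If $\tilde\psi=\tilde\Omega(\tilde\chi)$, then ${}^*\!R_{\tilde L}^{\tilde G}\tilde\chi=\varepsilon\,\tilde\psi|_{\tilde L}$ for a sign $\varepsilon$. Consequently $\tilde\chi\equiv\varepsilon\tilde\psi$ on $\tilde L$.*

*Proof.* For all $s,\lambda,\nu$ we have
$$\langle R_{\tilde L}^{\tilde G}\theta_{s,\lambda},\chi_{s,\nu}\rangle=\pm\langle R_{L_s}^{C_s}\lambda,\nu\rangle.\tag{4.1}$$
In classical types this is the commutation of Jordan decomposition with Lusztig induction [GM20, Thm 4.7.2]. In the other types all simple factors of $\tilde{\mathbf L}$ have type A, so its characters are uniform. Then (4.1) follows from the defining property of Jordan decomposition and the transitivity of Lusztig induction. In both cases $R_{\tilde L}^{\tilde G}$ is independent of the parabolic subgroup. So ${}^*\!R_{\tilde L}^{\tilde G}\tilde\chi$ is $\tilde N$-invariant.

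Take $s,\lambda,\nu$ as in Theorem 4.2(d), and let $\theta$ be a constituent of ${}^*\!R_{\tilde L}^{\tilde G}\tilde\chi$. Its semisimple label is $\tilde G^*$-conjugate to $s$. As the Sylow $d$-tori of $\mathbf C_s$ are $C_s$-conjugate, the conjugating element can be chosen to normalize $\tilde{\mathbf L}^*$. So up to $\tilde N$-conjugacy, $\theta=\theta_{s,\lambda'}$ for some $\lambda'$.

By (4.1), $\nu$ occurs in $R_{L_s}^{C_s}\lambda'$. Since $\mathbf L_s$ is a minimal $d$-split Levi subgroup, $\lambda$ and $\lambda'$ are $d$-cuspidal. They are therefore conjugate under $\mathrm N_{C_s}(\mathbf L_s)$ [BMM93, Thm 3.2]. By the equivariance of Jordan decomposition [CS13], $\theta$ is $\tilde N$-conjugate to $\theta_{s,\lambda}$.

Thus ${}^*\!R_{\tilde L}^{\tilde G}\tilde\chi$ and $\tilde\psi|_{\tilde L}$ are multiples of the same orbit sum. The multiplicities agree up to sign, by (4.1) and Theorem 4.2(d). The congruence follows from Lemmas 4.3 and 4.4. ∎

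### 4.C From $\tilde G$ to $G$

Call $\chi\in\mathrm{Irr}_{\ell'}(G)$ and $\psi\in\mathrm{Irr}_{\ell'}(N)$ *matched* if $\tilde\Omega$ maps $\mathrm{Irr}(\tilde G\mid\chi)$ onto $\mathrm{Irr}(\tilde N\mid\psi)$. This defines an $E$-equivariant bijection between the $\Delta$-orbits on the two sides. To prove Theorem 4.1, it suffices to find a linked pair of ratio $\pm1$ in any two matched orbits. Indeed, linked characters have equal stabilizers, so we can choose one such pair for each $O$-orbit and extend equivariantly.

Let $\chi,\psi$ be matched and split. Choose $\tilde\chi$ above $\chi$, and put $\tilde\psi=\tilde\Omega(\tilde\chi)$ and $J=\tilde G_\chi$. Let $\chi_1\in\mathrm{Irr}(J)$ and $\psi_1\in\mathrm{Irr}(\tilde N_\psi)$ be the Clifford correspondents of $\tilde\chi$ and $\tilde\psi$. They extend $\chi$ and $\psi$.

The next lemma is the argument of [S12, Thm 2.12]. We repeat it because we need its last assertion.

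**Lemma 4.6.** *We have $H_\chi=H_\psi$. Conditions (i) and (ii) hold for projective representations whose restrictions to $J$ and $\tilde N_\psi$ afford $\chi_1$ and $\psi_1$.*

*Proof.* The group $J/G$ is the annihilator of the stabilizer of $\tilde\chi$ in $\mathrm{Lin}(\tilde G/G)$, and similarly for $\psi$. So $\Delta_\chi=\Delta_\psi$. Since the characters are split, $E_\chi$ and $E_\psi$ are the stabilizers of their $\Delta$-orbits. So these agree too.

Choose a representation $\mathcal D_1$ affording $\chi_1$, and a representation $\mathcal D_2$ of $GE_\chi$ agreeing with it on $G$. Put $\mathcal P(ge)=\mathcal D_1(g)\mathcal D_2(e)$ for $g\in J$ and $e\in GE_\chi$. Its factor set is $(ge,g'e')\mapsto\lambda_e(g')$, where $\lambda_e\in\mathrm{Lin}(J/G)$ is determined by $\chi_1=\lambda_e\chi_1^e$.

Define $\mathcal P'$ in the same way on $\tilde N_\psi\hat N_\psi$. The equivariance of $\tilde\Omega$ gives $\psi_1=\lambda_e\psi_1^e$ for $e\in\hat N_\psi$, and (i) follows. Condition (ii) follows from Theorem 4.2(c). ∎

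**Proposition 4.7.** *If $\tilde G=J\,\mathrm Z(\tilde L)$, then $\chi$ and $\psi$ are linked with ratio $\pm1$.*

*Proof.* By Lemmas 4.3 and 4.6 and Proposition 2.5, it suffices to show that $\chi_1\equiv\varepsilon\psi_1$ on $J\cap\tilde L$. The index $m=|\tilde G:J|$ may be divisible by $\ell$. We therefore descend the equality in Proposition 4.5 before reducing modulo $\mathfrak l$.

Let $Y$ be the cocharacter group of the torus $\mathbf D=\tilde{\mathbf G}/\mathbf G$, so that $\tilde G/G\cong Y/(F-1)Y$. The preimage of $J/G$ in $Y$ defines an $F$-equivariant isogeny $\mathbf D'\to\mathbf D$ mapping $D'$ onto $J/G$. Let $\mathbf J\le\tilde{\mathbf G}\times\mathbf D'$ be the fibre product over $\mathbf D$. It is connected reductive with derived group $\mathbf G$, and $\mathbf J^F$ maps onto $J$. Let $\mathbf K\le\mathbf J$ be the preimage of $\tilde{\mathbf L}$.

Inflate all characters, and write ${}^*\!R$ for Lusztig restriction from $\mathbf J$ to $\mathbf K$. Lusztig restriction commutes with restriction to connected subgroups containing the derived group [Bo06, §10]. So ${}^*\!R\,\tilde\chi=\varepsilon\tilde\psi$ on $\mathbf K^F$.

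Now $\tilde\chi|_J=\sum_t\chi_1^t$ and $\tilde\psi|_{\tilde N_\psi}=\sum_t\psi_1^t$, where $t$ runs over a transversal of $\tilde G/J$ chosen in $\mathrm Z(\tilde L)$. Conjugation by $t$ commutes with ${}^*\!R$ and is trivial on $\mathbf K^F$. Hence $m\,{}^*\!R\chi_1=\varepsilon m\,\psi_1$ on $\mathbf K^F$. Cancel $m$ and apply Lemma 4.4 to $\mathbf K=\mathrm C^\circ_{\mathbf J}(Q)$. ∎

Proposition 4.7 applies when $\Delta_\chi=\Delta$, and when $\mathbf L$ is a torus. It also applies in type A, where $\tilde L$ has a cyclic direct factor on which the determinant is surjective.

In the remaining cases, $G$ has type B, C, D, ${}^2$D or $E_7$, and is not untwisted of type $D_4$. Moreover $q$ is odd, $d\ge3$, $E$ is abelian, $|\Delta|\in\{2,4\}$ and $\Delta_\chi\ne\Delta$. Put $E_0=E_\chi$. Then $O_\chi=\Delta_\chi E_0$ is abelian.

Since $m$ is now a power of $2$, Proposition 4.5 gives $\chi(1)\equiv\varepsilon\psi(1)$. By Lemma 4.6 and Proposition 2.5, the latter applied with the normal subgroup $G$, it remains to prove the following.

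**Proposition 4.8.** *The $\Delta$-orbits of $\chi$ and $\psi$ contain split characters lying in corresponding blocks.*

Proposition 4.5 gives $\sum_t\omega_{\chi^t}=\sum_t\omega_{\psi^t}$ on $\mathcal Z_1$, with $t$ running over $\Delta/\Delta_\chi$. On each side, the multiplicity of any term is a power of $2$. Distinct algebra homomorphisms are linearly independent. So we may fix $t\in\tilde L$ such that
$$\chi\text{ and }\psi^t\text{ lie in corresponding blocks.}\tag{4.2}$$

The group $E_0$ can be noncyclic only in untwisted type D with $q$ a square. It then contains the graph automorphism, which acts nontrivially on $\Delta$. So if $E_0$ centralizes $\Delta$, then $E_0$ is cyclic and $\psi^t$ is split. Proposition 4.8 holds in this case.

### 4.D Types D and ${}^2$D

We need one fact on orthogonal groups.

**Lemma 4.9.** *Let $V_0$ be a nondegenerate orthogonal space of even dimension over $\mathbb F_q$, with $q$ odd. If $\xi\in\mathrm{Irr}(\mathrm{SO}(V_0))$ is not $\mathrm O(V_0)$-invariant, then it is fixed by every automorphism of $\mathrm{SO}(V_0)$ induced by an element of $\mathrm{SO}(V_0\otimes\overline{\mathbb F}_q)$.*

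*Proof.* Let $\xi'$ be the other $\mathrm O(V_0)$-conjugate of $\xi$, and suppose $\xi(g)\ne\xi'(g)$. Then no element of $\mathrm O(V_0)\setminus\mathrm{SO}(V_0)$ centralizes $g$.

Consider the centralizer of $g$ in $\mathrm O(V_0\otimes\overline{\mathbb F}_q)$. Its component group is generated by $F$-stable components of determinant $-1$, one for each odd size of Jordan block at each of the eigenvalues $\pm1$ [SS70, IV.2]. By Lang's theorem such components have rational points. So there are none, and the centralizer is connected.

The geometric class of $g$ therefore contains a single class of $\mathrm{SO}(V_0)$. Hence the automorphisms in question fix $\xi-\xi'$, and so they fix $\xi$. ∎

*End of the proof of Proposition 4.8.* Assume that $E_0$ acts nontrivially on $\Delta$. Then $G=\mathrm{Spin}(V)$ with $\dim V$ even, and $\Delta\cong\mathrm Z(G)$ has order $4$. Being $E_0$-invariant, $\chi$ and $\psi$ are trivial on $[\mathrm Z(G),E_0]$, which is the kernel of $G\to\Omega(V)$. We work in $\Omega(V)$, and denote images by bars.

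Let $\gamma\in E$ be the graph automorphism and $\Delta_0=\mathrm C_\Delta(\gamma)$. We use the following facts; see [KL90, §§2.7, 2.8] and [CS26, §§2.C, 2.E].

- The automorphism $\gamma$ is induced by a reflection, and $E/\langle\gamma\rangle$ is cyclic.
- The group $\Delta_0$ has order $2$, equals $[\Delta,E]$, and is the only $E_0$-stable subgroup of that order. Hence $\Delta_\chi\le\Delta_0$.
- The quotient $\mathrm O(V)/\Omega(V)$ maps isomorphically onto $\Delta_0\times\langle\gamma\rangle$, with $\mathrm{SO}(V)$ mapping onto $\Delta_0$.
- Elements of $\Delta\setminus\Delta_0$ interchange the two elements of $\Delta_0\gamma$.

Write $V=V_1\perp V_0$, where $V_0$ is the fixed space of $\mathbf S$. By [GM20, Example 3.5.15],
$$\mathrm N_{\mathrm O(V)}(\mathbf S)=N_1\times\mathrm O(V_0),\qquad\bar L=\Omega(V)\cap(T_1\times\mathrm{SO}(V_0)),$$
where $N_1\le\mathrm O(V_1)$ and $T_1$ is a maximal torus of $\mathrm{SO}(V_1)$. By Lang's theorem $T_1\not\le\Omega(V)$. Since $\Phi_d$ does not divide its polynomial order, $\mathrm O(V_0)$ is an $\ell'$-group. It therefore centralizes $\bar P$.

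If $\psi^t|_L=\psi|_L$, then $\chi$ and $\psi$ lie in corresponding blocks, by (4.2) and Lemmas 4.3 and 2.1. So assume $\psi^t|_L\ne\psi|_L$. Since $T_1$ centralizes $\bar L$ and maps onto $\Delta_0$, the image of $t$ is not in $\Delta_0$.

Choose $\tau\times\varphi\in\mathrm{Irr}(N_1\times\mathrm O(V_0))$ above $\psi^t$. The constituents of $\psi^t|_{\bar L}$ are the restrictions of characters $\lambda\times\xi$ of $T_1\times\mathrm{SO}(V_0)$, with $\xi$ below $\varphi$. If $\varphi=\varphi\cdot\det$, Lemma 4.9 shows that they are all $\tilde L$-invariant, against our assumption.

So $\varphi$ and $\varphi\cdot\det$ are distinct irreducible characters of an $\ell'$-group. Hence $\varphi(x)\not\equiv0$ for some $x\in\mathrm O(V_0)\setminus\mathrm{SO}(V_0)$. As $\tau(1)$ is prime to $\ell$, some constituent $\rho$ of $\tau\times\varphi$ on $\bar N\langle x\rangle$ has $\rho(x)\not\equiv0$. After conjugating $\rho$ and $x$, we may assume that $\rho$ lies above $\psi^t$. Then $\rho$ and $\rho\cdot\det$ are two extensions of $\psi^t$. By Lemma 2.1 they lie in different blocks.

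If the image of $x$ in $O$ is $\gamma$, put $(\chi',\psi')=(\chi,\psi^t)$. Otherwise conjugate by $t^{-1}$, and put $(\chi',\psi')=(\chi^{t^{-1}},\psi)$. In both cases $\chi'$ and $\psi'$ lie in corresponding blocks, and one of them is split. Moreover $\psi'$ has two extensions to $\mathrm N_{G\langle\gamma\rangle}(\mathbf S)$, lying in different blocks.

By the Harris–Knörr theorem [N98, Thm 9.28], two blocks of $G\langle\gamma\rangle$ cover $\mathrm{bl}(\chi')$. So $\chi'$ has one extension in each. Block induction matches the two extensions of $\chi'$ with those of $\psi'$.

In particular $\gamma$ fixes both $\chi'$ and $\psi'$. Their stabilizers in $O$ are $\Delta_\chi E_0$ and its conjugate by $t^{\pm1}$. So $\Delta_\chi E_0$ contains both elements of $\Delta_0\gamma$. It follows that $\Delta_\chi=\Delta_0$ and $\gamma\in E_0$, and that both stabilizers equal $\Delta_0E_0$.

As $E_0/\langle\gamma\rangle$ is cyclic, $\chi'$ is split if and only if its two extensions to $G\langle\gamma\rangle$ are $E_0$-invariant. The analogous statement holds for $\psi'$. The matching of extensions is equivariant, and one of the two characters is split. Hence both are. ∎

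Together with the last assertion of Lemma 4.3, this proves Theorem 4.1.

## 5 The remaining simple groups

### 5.A Two criteria

In this section $G$ is quasisimple, $\ell$ is odd and $M=\mathrm N_G(P)$.

**Lemma 5.1.** *If $\mathrm C_G(P)\le P\,\mathrm Z(G)$ and $\mathrm{Out}(G)$ embeds in the product of $\mathfrak S_3$ and an abelian group, then $G$ is good.*

*Proof.* By [CS26, Thm B] there is an equivariant bijection satisfying (i) and (ii). It preserves central characters. So it respects blocks, by (2.1) and Lemma 2.1. Apply Proposition 2.5 with $J=G$. ∎

For a block $B$ of maximal defect and $r\in\mathbb F_\ell^\times/\{\pm1\}$, let $m_r(B)$ be the number of its characters of degree congruent to $\pm r$. Let $b$ be its Brauer correspondent. We say that $B$ satisfies (IN) if $m_r(B)=m_r(b)$ for all $r$. We say that it satisfies (AM) if the sums over $r$ agree.

**Lemma 5.2.** *Let $B$ be a block of $G$ of maximal defect. Assume that $\mathrm{Aut}(G)_B$ is induced by a group $\hat G$ with $|\hat G:G|\le2$ and $\mathrm C_{\hat G}(G)=\mathrm Z(G)$.*

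*(a) The pairs of any $\mathrm N_{\hat G}(P)$-equivariant bijection $\mathrm{Irr}_{\ell'}(B)\to\mathrm{Irr}_{\ell'}(b)$ are linked.*

*(b) Such a bijection exists if $B$ and the blocks of $\hat G$ covering it satisfy (AM). If they satisfy (IN), there is one with all ratios $\pm1$.*

*Proof.* (a) Characters in corresponding blocks lie over the same character of $\mathrm Z(G)_{\ell'}$. Those of $\ell'$-degree are trivial on $\mathrm Z(G)_\ell\le[P,P]$. As $\hat G/G$ is cyclic, (i) and (ii) hold, and Proposition 2.5 applies.

(b) We may assume $\hat G\ne G$. Among the characters of degree $\pm r$, let $a_r$ be the number of fixed points of $\hat G/G$ in $B$ minus the number in $b$. Define $c_r$ in the same way for orbits of length two.

Assume (IN). For $G$ it gives $a_r+2c_r=0$. For $\hat G$, summed over the covering blocks by the Harris–Knörr theorem, it gives $2a_r+c_{r/2}=0$. So $c_{r/2}=4c_r$ for all $r$. Taking $|c_r|$ maximal shows that all $c_r$ and $a_r$ vanish. Under (AM), the same two equations hold after summing over $r$, and they force both sums to vanish. ∎

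### 5.B The group $O_8^+(2)$

This group is a composition factor of the Weyl group of type $E_8$, so it is needed when Theorem 4.1 is used in the induction.

**Lemma 5.3.** *The universal covering group $2^2.O_8^+(2)$ is very good for $\ell=5$.*

*Proof.* In $S=O_8^+(2)$, a Sylow $5$-subgroup is the group of rational points of a Sylow $4$-torus. It is self-centralizing of order $25$, and its automizer is the reflection group $G(4,2,2)$ of order $16$. Theorem 4.1 deals with the characters of $S$.

Triality permutes the three nontrivial central characters. So by Lemma 5.2(a), it remains to compare the faithful characters of $W'=2.S$ and $\mathrm N_{W'}(P)$ under the action of $W=W(E_8)$. Here "faithful" means nontrivial on $-1$. On each side, those of $5'$-degree lie in a single block.

By [Atlas], $W'$ has sixteen such characters. Eight are $W$-invariant, of degrees
$$56,\ 1296,\ 4096,\ 4536\ (\equiv\pm1)\qquad\text{and}\qquad8,\ 112,\ 448,\ 1008\ (\equiv\pm2).$$
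The others form four pairs, of degrees $224$ and $3584$ $(\equiv\pm1)$, and $672$ and $1008$ $(\equiv\pm2)$. By [CS26, Thm B], the local side also has eight invariant characters and four pairs.

From $W(A_4)^2\le W$ we see that $(C_5\rtimes C_4)^2\times\langle-1\rangle$ has index $2$ in $\mathrm N_W(P)$. Its orbits on $\mathrm{Irr}(P)\setminus\{1\}$ have lengths $4,4,16$. The group $\mathrm N_{W'}(P)$ has three orbits of length $8$, and each lies under two faithful characters of degree $8$. Two of these orbits are interchanged by $\mathrm N_W(P)$, which gives two pairs. The third has abelian stabilizers in $\mathrm N_W(P)/P$, so the two characters above it are invariant.

The other ten characters are trivial on $P$, and the squares of their degrees sum to $16$. So eight are linear and two have degree $2$. The latter are invariant, because $\mathrm N_W(P)/P$ has an abelian subgroup of index $2$. The two remaining pairs therefore consist of linear characters, and the counts agree in both residue classes. ∎

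### 5.C Proof of Theorems A and B

**Theorem 5.4.** *Let $S$ be a nonabelian simple group of order divisible by $\ell$, and let $G$ be its universal covering group. Then $G$ is good. If $S\notin\mathcal E_\ell$, it is very good.*

*Proof.* The inductive Alperin–McKay condition, in its formulation through $\geq_b$ [S18], implies that $G$ is good, by Lemma 2.3. For $\ell=2$ it holds by [Ru25]. Assume from now on that $\ell$ is odd.

(1) *Cyclic Sylow subgroups.* The inductive Alperin–McKay condition holds with $M=\mathrm N_G(P)$, by [KS16, Thm 1.1]. The bijection constructed there matches exceptional characters with exceptional characters. By the proof of [IN02, Thm 2.1], such a bijection has ratios $\pm1$. In the other cases we may assume that $P$ is noncyclic.

(2) *Lie type in characteristic $\ell$* (compare [S13]). By [GLS98, Cor. 3.1.4], an $\ell'$-automorphism centralizing $P$ is trivial. So (ii) implies (iii), and the bijection $\chi\mapsto\psi$ of [CS26, Thm B] is a linking. We show that it is signed when $\ell\ge5$.

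Write $G=\mathbf G^F\le\tilde G$ and $\mathrm N_G(P)=P\rtimes T$, and let $\tilde T\ge T$ be the corresponding maximal torus of $\tilde G$. The $\tilde T$-orbits of $\chi$ and $\psi$ have the same length $m$, which is prime to $\ell$.

A character of $\tilde G$ above $\chi$ has degree $m\chi(1)$. By Jordan decomposition and [Ma07, Thm 6.8], it is semisimple. So its degree is a product of values $\Phi_i(q)\equiv\pm1$.

If $\psi$ lies above the linear character $\varphi$ of $P$, Clifford theory gives $\psi(1)=|T:T_\varphi|$ and $m=|\tilde T:T\tilde T_\varphi|$. So $m\psi(1)=|\tilde T:\tilde T_\varphi|$. Since $\tilde{\mathbf G}$ has connected centre, this is a product of numbers $q^a-1$ [Ca85, §8.1]. Thus $\chi(1)\equiv\pm\psi(1)$.

(3) *Alternating groups of degree at least $8$.* All blocks of maximal defect of $2.\mathfrak A_n$ and $2.\mathfrak S_n$ satisfy (IN), by [Fo03], [Na09] and [Gr11]. Apply Lemma 5.2.

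(4) *Lie type in characteristic different from $\ell$, with $G=\mathbf G^F$.* Theorem 4.1 applies unless $\ell=3$ and $G$ is $\mathrm{SL}_3$, $\mathrm{SU}_3$, $G_2$ or ${}^2F_4$. In these cases the centralizer of a central element of order $3$ of $P$ is a group $\mathrm{SL}_3$ or $\mathrm{SU}_3$. In it $P$ is nonabelian, hence absolutely irreducible. So $\mathrm C_G(P)\le P$, and Lemma 5.1 applies.

(5) *The group $\mathfrak A_7$, the Tits group, and exceptional Schur multipliers.* The pairs not yet covered are these:

| $\ell$ | $S$ |
|---|---|
| $3$ | $\mathfrak A_7$, $L_3(4)$, $U_6(2)$, $S_6(2)$, $O_8^+(2)$, $G_2(4)$, $F_4(2)$, ${}^2E_6(2)$, ${}^2F_4(2)'$ |
| $5$ | $O_8^+(2)$, $G_2(4)$, $F_4(2)$, ${}^2E_6(2)$, ${}^2F_4(2)'$ |
| $7$ | $F_4(2)$, ${}^2E_6(2)$ |

In each case $\mathrm{Out}(S)$ embeds in $\mathfrak S_3\times C_2$. The centralizer orders in [Atlas] show that $\mathrm C_G(P)\le P\,\mathrm Z(G)$, except for ${}^2E_6(2)$ with $\ell=5$. Apart from that pair, $G$ is good by Lemma 5.1.

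Let $S={}^2E_6(2)$ and $\ell=5$. Theorem 4.1, in which now $M=\mathrm N_G(P)$, covers the blocks that are trivial on $\mathrm Z(G)_2$. The other blocks have stabilizer of order at most $2$ in $\mathrm{Out}(S)$. Their defect groups are abelian of order $25$, so all their characters have height zero. By [OAI26], every block of every finite group has as many irreducible Brauer characters as conjugacy classes of weights. By [KR89], a block with abelian defect groups then has as many ordinary characters as its Brauer correspondent. So (AM) holds for the blocks in Lemma 5.2, and $G$ is good.

For $\ell\ge5$, the only groups in the table outside $\mathcal E_\ell$ are $O_8^+(2)$ and ${}^2F_4(2)'$. The first is treated in Lemma 5.3. The second has trivial intersection Sylow $5$-subgroups. Blocks with trivial intersection defect groups satisfy (IN) by [AE05], so Lemma 5.2 applies.

(6) *Sporadic groups.* The inductive Alperin–McKay condition has been verified by Breuer [Bre], so $G$ is good. Let $\ell\ge5$ and $S\notin\mathcal E_\ell$, with $P$ noncyclic. For $S=McL$ and $\ell=5$, the Sylow subgroups have trivial intersections, and we conclude as for the Tits group.

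Otherwise $S$ is $Co_2$, $Co_3$, $Ly$, $Th$, $J_4$ or the Monster. Then $G=S$, $\mathrm{Out}(S)=1$ and $\mathrm C_S(P)\le P$ [Atlas]. So there is a single block of maximal defect. For it, (IN) is Conjecture A of [IN02], which is verified there for the sporadic simple groups. Apply Lemma 5.2. ∎

*Proof of Theorems A and B.* By Theorem 5.4, the hypothesis of Theorem 3.5 holds. Its conclusion is Theorem B. Theorem A follows on taking $A=X$ and applying Lemma 2.1(b). ∎

**Remark 5.5.** Suppose that, for each of the 21 pairs $(\ell,S)$ with $S\in\mathcal E_\ell$, condition (IN) holds for the blocks of maximal defect of the universal covering group and of its extensions by an outer automorphism of order $2$. Then Lemma 5.2, together with Theorem 4.1 for ${}^2E_6(2)$, shows that these groups are very good. The restriction on composition factors in Theorems A and B could then be dropped.
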